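\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ddc}{\sqrt{-1}\,\partial\overline{\partial}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\aj}[1]{\mathfrak{a}_{#1}}
\newcommand{\ep}{\epsilon}
\newcommand{\La}{\Lambda}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}]}{\hfill$\Box$\end{trivlist}}
\numberwithin{equation}{section}

\begin{document}

\centerline{\bf POLYNOMIAL CURVATURE GROWTH OF IMMORTAL}
\centerline{\bf K\"AHLER-RICCI FLOWS ON PROJECTIVE MANIFOLDS}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
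\end{center}

\section{Introduction}

In \cite{Ha}, Hamilton divided the Ricci flows which exist for all positive time into two classes. A flow is of Type III if $t|\Rm|$ stays bounded, and of Type IIb otherwise. The definition puts no limit on how fast the curvature of a Type IIb flow can grow. This paper gives such a limit for the K\"ahler-Ricci flow
\begin{equation} \label{flow}
\frac{\partial \omega}{\partial t} = -\Ric(\omega), \qquad \omega(0)=\omega_0,
\end{equation}
on a projective manifold $X$ of dimension $n$.

The solution of (\ref{flow}) is immortal exactly when $K_X$ is nef \cite{Ca, Ts, TiZ}. As is customary, we assume that $K_X$ is semiample, so that there is a canonical fibration $f: X \rightarrow B$. Song and Tian \cite{ST1} identified the limit of the normalized flow with a twisted K\"ahler-Einstein metric on $B$, and bounded its scalar curvature \cite{ST2}. Smooth convergence away from the singular fibers is due to Hein, Lee and Tosatti \cite{HLT}, and Gromov-Hausdorff convergence to Lee, Tosatti and J. Zhang \cite{LTZ}.

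Less is known about the full curvature tensor. Tosatti and Y.G. Zhang \cite{TZ} showed that the flow is of Type IIb if $X$ contains a rational curve, or if the smooth fibers are not finite quotients of tori. In the second case Fong and Y.S. Zhang \cite{FZ} found the exact rate near a smooth fiber. The question of effective rates at a singular fiber was raised in \cite[Remark 2.3]{Zh}. The known local estimates degenerate quickly there (see the survey \cite{To}). The usual global maximum principle argument gives a bound which is exponential in $t$, and we know of no better general bound in the literature. We prove the following.

\bigskip
\noindent
{\bf Main Theorem} {\it Let $X$ be a projective manifold with $K_X$ semiample, and let $\omega_0$ be any K\"ahler metric on $X$. There are constants $C, N$, and $C_k, N_k$ for $k\ge0$, such that the solution of (\ref{flow}) satisfies
$$ C^{-1}(1+t)^{-N}\omega_0 \le \omega(t) \le C(1+t)^N \omega_0, \qquad |\nabla^k \Rm|_{\omega(t)} \le C_k (1+t)^{N_k}$$
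on $X \times [0,\infty)$.}
\bigskip

There is no hypothesis on the Kodaira dimension, on the singular fibers or on the singularities of $B$. In the time variable $s=\log(1+t)$ of the normalized flow, the theorem says that the curvature grows at most like $e^{Ns}$. Growth of order $e^s$ does occur \cite{FZ}, so the bound has the right form, though we do not determine the best exponent. A proof of the abundance conjecture has been announced in \cite{OA}. We do not use it, but with it the theorem covers every immortal K\"ahler-Ricci flow on a projective manifold. Non-projective K\"ahler manifolds are not treated here.

The main point is that the potential $\phi$ of the flow, whose oscillation is of order $t$, lies within $C\log t$ of a quasi-plurisubharmonic function on $B$. This function is then used as a barrier in the Schwarz lemma. Three of our tools come from earlier work. Moser iteration applied to the exponential of a potential is due to Weinkove \cite{We}, and we use it in the form of \cite{TW}. Sections on $B$ were used to approximate the limiting potential in \cite{LTZ}. The use of Skoda's division theorem to play a Bergman kernel bound against the distance to a point goes back to Pflug \cite{Pf}.

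Section 2 fixes notation and lists the results that we quote. Section 3 bounds the metric in terms of the distance from $\phi$ to an arbitrary barrier. In section 4 the barrier is constructed, and the bound $C\log t$ is reduced to an induction on subvarieties of $B$. The inductive step occupies section 5. The main theorem is deduced in section 6.

\section{Preliminaries and notation}

Choose $\ell$ so that $\ell K_X$ defines a morphism $f:X\rightarrow B\subset \mathbf{P}^M$ with connected fibers onto a normal variety of dimension $\kappa$. If $\kappa=0$ the flow converges smoothly \cite{Ca}, so we assume that $\kappa\ge1$. Let $\omega_B$ be the curvature of the Fubini-Study metric on $\OO(1)$, and put $\chi=f^*\omega_B$. A {\it section of degree $m$} is an element $s$ of $H^0(B,\OO(m))=H^0(X,f^*\OO(m))$, and $|s|$ is its pointwise norm. Functions on $B$ are identified with their pull-backs to $X$. Distances on $B$ are chordal distances in $\mathbf{P}^M$, and $B_r(y)$ is a ball in $B$.

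Let $\Omega$ be a volume form with $\ddc\log\Omega=\chi/\ell$. Then
$$\omega(t)=\omega_0+\frac{t}{\ell}\chi+\ddc\phi, \qquad \dot\phi=\log\frac{\omega^n}{\Omega}, \qquad \phi(0)=0.$$
We have $(\partial_t-\Delta)\dot\phi=\ell^{-1}\tr_\omega\chi\ge0$. Also $\ddot\phi=-R\le C/(1+t)$, by the standard lower bound for the scalar curvature. Hence
\begin{equation} \label{basic}
-C\le\dot\phi\le C\log(2+t), \qquad |\phi|\le Ct\log(2+t).
\end{equation}

By Ambro's theorem \cite[Theorem 0.2]{Am} there is an effective $\mathbf{Q}$-divisor $\Gamma$ such that $(B,\Gamma)$ is klt and $K_X\sim_{\mathbf{Q}}f^*(K_B+\Gamma)$. The Fubini-Study metric on $K_B+\Gamma$ determines an adapted measure $\mu$ on $B$. It has finite mass and satisfies $\mu\ge C^{-1}\omega_B^\kappa$. On $B_{\mathrm{reg}}\setminus\Gamma$ it is a smooth volume form with Ricci form $-\omega_B/\ell$.

Let $z=(z_1,\ldots,z_M)$ be coordinates on an affine chart $\{\sigma_0\neq0\}$ of $\mathbf{P}^M$, and let $U\subset B_{\mathrm{reg}}\setminus\Gamma$ be an affine open set in this chart. A holomorphic section of $\OO(m)$ on $U$ which lies in $L^2(\mu)$ extends to $B_{\mathrm{reg}}$, and so to $B$ by normality. We use the following theorems on the Stein manifold $U$ (see \cite{De}).

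\begin{enumerate}
\item[(H)] (H\"ormander) Suppose that $\ddc\Phi+(m-1)\omega_B\ge\Theta$ for a K\"ahler form $\Theta$. For each $\dbar$-closed $(0,1)$-form $g$ with values in $\OO(m)$ there is a solution of $\dbar u=g$ with $\int|u|^2e^{-\Phi}d\mu\le\int|g|_\Theta^2e^{-\Phi}d\mu$, provided the right side is finite.
\item[(S)] (Skoda \cite{Sk}) Suppose that $\ddc\Phi+(m-1)\omega_B\ge0$ and $p\in\mathbf{C}^M$. A holomorphic section $F$ of $\OO(m)$ can be written $F=\sum(z_i-p_i)F_i$, with $F_i$ holomorphic and
$$\int\frac{|F_i|^2e^{-\Phi}}{|z-p|^{2\kappa+2}}\,d\mu\le C\int\frac{|F|^2e^{-\Phi}}{|z-p|^{2\kappa+4}}\,d\mu,$$
provided the right side is finite.
\end{enumerate}

We also need the following standard consequence of the Ohsawa-Takegoshi theorem \cite{OT, De}.

\begin{enumerate}
\item[(OT)] There is an ample Hermitian line bundle $H$ on $X$, with $T_X\otimes H$ globally generated, which has this property. For every Hermitian line bundle $L$ with curvature at least $-\omega_0$ and every $x\in X$, there is $S\in H^0(X,L\otimes H)$ with $|S(x)|=1$ and $\int|S|^2\omega_0^n\le C$.
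\end{enumerate}

A semialgebraic function $(0,1]\rightarrow[0,\infty)$ is $O(r^{-N})$ as $r\rightarrow0$, for some $N$. If it tends to zero, it is $O(r^\gamma)$ for some $\gamma>0$ \cite{BCR}. Here is a first application.

\begin{lemma} \label{chain}
There are $C$ and $\gamma_0\in(0,1]$ with the following property. Suppose that a function $u$ is constant on the fibers of $f$, and is locally $L$-Lipschitz on $f^{-1}(B_r(y))$. Then $|u(y')-u(y)|\le CL\,\dist(y,y')^{\gamma_0}$ whenever $C\,\dist(y,y')^{\gamma_0}\le r$.
\end{lemma}
\begin{proof}
Measure distances on $X$ in a projective embedding. Minimize $\dist(x_1,x_2)+\dist(x_3,x_4)$ subject to $f(x_1)=y$, $f(x_2)=f(x_3)$ and $f(x_4)=y'$. The minimum is a semialgebraic function of $(y,y')$. By compactness it tends to zero uniformly as $\dist(y,y')\rightarrow0$, so it is at most $C\,\dist(y,y')^{\gamma_0}$. Now follow $u$ from $x_1$ to $x_2$ and from $x_3$ to $x_4$.
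\end{proof}

Constants $C$, $\gamma>0$ and terms $O(1)$ may change from line to line. They never depend on $t$, on the parameter $T$ below, or on a point of $X$ or $B$.

\section{Second order estimate}

The barrier in the next estimate need not be smooth, and its size does not enter.

\begin{theorem} \label{C2}
There are constants $A$ and $C$ with the following property. Let $t_0\ge0$, and let $\psi$ be a continuous function on $X$ with $(t_0/\ell)\chi+\ddc\psi\ge0$. Then at time $t_0+1$,
$$\tr_\omega\omega_0\le C\exp\Big(A\big(\phi-\psi-\inf_{X\times[t_0,t_0+1]}(\phi-\psi)\big)\Big).$$
\end{theorem}
\begin{proof}
Put $u=\tr_\omega\omega_0$. The parabolic form of Yau's Schwarz lemma \cite{Ya, ST1} gives $(\partial_t-\Delta)\log u\le C_0u$. Let $A=C_0+1$, and consider
$$Q=(t-t_0)\log u-A(\phi-\psi)$$
on $X\times[t_0,t_0+1]$. Suppose that $Q$ has its maximum at $(x,t)$ with $t>t_0$. Up to a constant, the smooth function $A\phi-(t-t_0)\log u$ touches $A\psi$ from above at $x$. Its Laplacian there is therefore at least $-A(t_0/\ell)\tr_\omega\chi$. We also have $\partial_tQ\ge0$ and $\Delta\phi\le n-u-(t_0/\ell)\tr_\omega\chi$. Combining these, and using (\ref{basic}),
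$$0\le\log u+C_0u-A\dot\phi+A(n-u)\le\log u-u+C.$$
So $u\le C$ at this point. Hence $Q\le C-A\inf(\phi-\psi)$ everywhere. The same inequality is clear if the maximum occurs at $t=t_0$. Now put $t=t_0+1$.
\end{proof}

\section{Zero order estimate}

The estimate in this section concerns one time slice, and uses only an upper bound for the volume form.

\begin{theorem} \label{C0}
Given $a>0$, there are $C$ and $T_0$ such that the following holds for $T\ge T_0$. Suppose that $\phi\in C^\infty(X)$ satisfies
$$\omega_\phi=\omega_0+T\chi+\ddc\phi>0,\qquad\omega_\phi^n\le T^a\omega_0^n,\qquad|\phi|\le aT\log T.$$
Then there is a continuous function $\psi$ with $T\chi+\ddc\psi\ge0$ and
$$\psi\le\phi\le\psi+C\log T.$$
\end{theorem}

Throughout this section and the next, $\phi$ is as in the theorem and $T$ is sufficiently large. Define $\psi$ to be the supremum of all functions $v$ on $X$ such that
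\begin{equation} \label{envelope}
T\chi+\ddc v\ge0,\qquad v\le\phi,\qquad v\ \textrm{is $e^{T^2}$-Lipschitz}.
\end{equation}
Then $\psi$ itself satisfies (\ref{envelope}), and $|\psi|\le aT\log T$. It is plurisubharmonic on the fibers, so it is a function on $B$. We must show that $\phi\le\psi+C\log T$.

We begin with an inequality of Bernstein-Markov type.

\begin{lemma} \label{moser}
Fix an integer $q\ge1$ and $\alpha>0$. Every section $s$ of degree $m=qT+O(1)$ satisfies
\begin{equation} \label{BM1}
|s|^2\le T^Ce^{q\psi}\left(\int_X(|s|^2e^{-q\phi})^\alpha\omega_0^n\right)^{1/\alpha}
\end{equation}
and
\begin{equation} \label{BM2}
|s|^2\le T^Ce^{q\psi}\int_B|s|^2e^{-q\psi}d\mu.
\end{equation}
\end{lemma}
\begin{proof}
Normalize the integral in (\ref{BM1}) to be $1$. The mean value inequality and Cauchy's estimates give $|s|+|\nabla s|\le e^{CT\log T}$. Put
$$v=\frac{T}{m}\log\left(|s|^2+e^{-qaT\log T}\right).$$
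This function is smooth and $e^{T^2}$-Lipschitz, and $T\chi+\ddc v\ge0$. Since $|v|\le CT\log T$ and $m/T=q+O(1/T)$, we have
$$qv=\log\left(|s|^2+e^{-qaT\log T}\right)+O(\log T).$$
Thus $u=v-\phi$ satisfies $\int e^{q\alpha u}\omega_0^n\le T^C$.

The form $\omega_v=\omega_0+T\chi+\ddc v$ is at least $\omega_0$. For $p>0$, integration by parts gives
\begin{align*}
\int e^{pu}(\omega_\phi^n-\omega_v^n)&=p\int e^{pu}\sqrt{-1}\,\partial u\wedge\dbar u\wedge\sum_{j=0}^{n-1}\omega_\phi^j\wedge\omega_v^{n-1-j}\\
&\ge p\int e^{pu}\sqrt{-1}\,\partial u\wedge\dbar u\wedge\omega_0^{n-1}.
\end{align*}
Hence $\int|\nabla e^{pu/2}|^2\omega_0^n\le CpT^a\int e^{pu}\omega_0^n$. By the Sobolev inequality for $\omega_0$, there is $\rho>1$ with
$$\|e^u\|_{p\rho}\le\big(C(1+p)T^a\big)^{1/p}\|e^u\|_p.$$
Iterating from $p=q\alpha$ gives $\sup e^u\le T^C$. So $v-C\log T$ satisfies (\ref{envelope}), and $v\le\psi+C\log T$. This proves (\ref{BM1}).

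Put $\nu=\chi^\kappa\wedge\omega_0^{n-\kappa}$. Its push-forward to $B$ is a constant multiple of $\omega_B^\kappa$. The function $\nu/\omega_0^n$ is locally comparable to a sum of squares of minors of $df$, so a small negative power of it is integrable. For small $\alpha$, H\"older's inequality therefore gives $(\int_Xg^\alpha\omega_0^n)^{1/\alpha}\le C\int_Bg\,d\mu$ for all $g\ge0$ on $B$. Since $\psi\le\phi$, (\ref{BM2}) follows.
\end{proof}

Next we compare $\phi$ with sections away from a fixed divisor. Define
$$h_m(y)=\sup\{|s(y)|\ :\ s\ \textrm{has degree $m$ and}\ |s|^2\le e^\psi\}.$$
Then $0<h_m\le h_{m+1}$, as one sees by multiplying by a linear form whose norm attains its maximum $1$ at $y$.

\begin{lemma} \label{divisor}
There are a nonzero section $J$ and an integer $b_0\ge0$, both independent of $T$ and $\phi$, such that for $m_0=\lceil T\rceil+b_0$:
\begin{enumerate}
\item[(i)] $|J|^2e^\phi\le T^Ch_{m_0}^2$;
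\item[(ii)] if $s$ has degree $m_0$ and $|s|^2\le e^\psi$, then $|J||\nabla s|\le T^Ce^{\psi/2}$ on $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $r$ be the rank of the torsion-free sheaf $f_*H$. For some $k$ we can choose $\eta_1,\ldots,\eta_r\in H^0(X,H\otimes f^*\OO(k))$ which form a basis at the generic point of $B$. The cokernel of the resulting injection $\OO(-k)^r\rightarrow f_*H$ is killed by a nonzero section $J$, whose degree we may write as $k+b_0$ with $b_0\ge0$. So every $S\in H^0(X,H\otimes f^*\OO(m))$ has an expansion
$$JS=\sum_js_j\eta_j,$$
with $s_j$ of degree $m+b_0$. Write $|\mathbf{s}|^2=\sum|s_j|^2$. We claim that if $m=T+O(1)$, then
\begin{equation} \label{coeff}
|\mathbf{s}|\le T^Ce^{\psi/2}\int_X|S|e^{-\phi/2}\omega_0^n.
\end{equation}

Let $X'$ be a resolution of the main component of the $r$-fold fiber product of $X$ over $B$. The determinant $D=\det(\eta_j(x_i))$ is a nonzero holomorphic section of a line bundle on $X'$. Let $\nu_y$ be the measure $\omega_0^{n-\kappa}$ on a smooth fiber $f^{-1}(y)$. The measure $\nu_y^{\otimes r}\,\omega_B^\kappa(y)$ is given by a smooth form on $X'$, so the set $\{|D|\le\tau\}$ has measure at most $C\tau^\gamma$.

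Put $G_\tau=\{|S|<\tau|\mathbf{s}|\}\subset X$. If $x_1,\ldots,x_r$ are points of $G_\tau$ in the same fiber, then Cramer's rule gives $|D|\le C\tau$. Hence $\int\nu_y(G_\tau)^r\omega_B^\kappa\le C\tau^\gamma$. Two applications of H\"older's inequality show that first $\nu(G_\tau)$, and then the $\omega_0$-volume of $G_\tau$, is at most $C\tau^\gamma$, with a smaller $\gamma$. So $\int(|\mathbf{s}|/|S|)^\delta\omega_0^n\le C$ for a small fixed $\delta>0$, uniformly in $S$. By the Cauchy-Schwarz and H\"older inequalities,
$$\int(|\mathbf{s}|e^{-\phi/2})^{\delta/2}\omega_0^n\le C\left(\int|S|e^{-\phi/2}\omega_0^n\right)^{\delta/2},$$
and (\ref{coeff}) follows from (\ref{BM1}).

For (i), apply (OT) to $f^*\OO(\lceil T\rceil)$ with its metric multiplied by $e^{-\phi}$. Given $x$, we obtain $S$ with $|S(x)|^2=e^{\phi(x)}$ and $\int|S|^2e^{-\phi}\omega_0^n\le C$. Now use (\ref{coeff}) and $|J||S|\le C|\mathbf{s}|$.

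For (ii), let $\xi$ and $\sigma$ run over bases of $H^0(X,T_X\otimes H)$ and $H^0(B,\OO(1))$. The section $S=\sigma\nabla_\xi s-m_0s\nabla_\xi\sigma$ is holomorphic. The Laplacian of $\log|s|^2$ is a measure of total variation at most $Cm_0$, so Green's formula gives $\int(|\nabla s|/|s|)\,\omega_0^n\le Cm_0$. As $|s|^2\le e^\phi$, we get $\int|S|e^{-\phi/2}\omega_0^n\le Cm_0$. By (\ref{coeff}), $|J||S|\le T^Ce^{\psi/2}$. The $\xi$ and $\sigma$ generate their bundles, so (ii) follows.
\end{proof}

It remains to remove the factor $J$ from (i). Let $\Sigma$ be a proper Zariski closed subset of $B$. For $y\notin\Sigma$, put
$$\La_\Sigma(y)=\frac{T}{\min(1,\dist(y,\Sigma))},$$
so that $\La_\emptyset=T$. Call $\Sigma$ {\it good} if there are integers $C_0$ and $b$ with the following property. For all large $T$, all $\phi$ and all $y\notin\Sigma$, there is a section $s$, of degree between $T$ and $T+b$, such that
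\begin{equation} \label{good}
\La^{-C_0}e^\phi\le|s|^2\le e^\psi\quad\textrm{on}\ f^{-1}\big(B_{\La^{-C_0}}(y)\big),\qquad\La=\La_\Sigma(y).
\end{equation}

\begin{lemma} \label{start}
The set $\Sigma=\{J=0\}$ is good.
\end{lemma}
\begin{proof}
Write $h=h_{m_0}$. By the \L ojasiewicz inequality, $|J|\ge\La^{-C}$ on $B_{1/\La}(y)$. On the preimage of this ball, Lemma \ref{divisor} gives $e^\phi\le\La^Ch^2$, and $|\nabla s|\le\La^Ch$ for every $s$ in the definition of $h$. So $\log h$ is locally $\La^C$-Lipschitz there. By Lemma \ref{chain}, $h\le2h(y)$ on a ball of radius $\La^{-C}$. Choose $s$ with $|s(y)|=h(y)$. Applying Lemma \ref{chain} to $|s|$ gives $|s|\ge h(y)/2\ge h/4$ on a smaller ball of the same form.
\end{proof}

The inductive step is the following proposition, which is proved in the next section.

\begin{proposition} \label{key}
If $\Sigma$ is good and nonempty, then some Zariski closed set $\Sigma'\subsetneq\Sigma$ is good.
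\end{proposition}

\begin{proof}[Proof of Theorem \ref{C0}]
By Lemma \ref{start}, Proposition \ref{key} and Noetherian induction, the empty set is good. Then (\ref{good}) gives $\phi\le\psi+C_0\log T$ on all of $X$.
\end{proof}

\section{The inductive step}

Let $\Sigma$ be good, with constant $C_0$, and let $Z$ be one of its irreducible components. We will show that a section which is nearly as large as possible at a general point $y\in Z$ has no zeros close to $y$.

\subsection*{Resolutions along $Z$}

A closed point of a klt pair admits a plt blow-up \cite{Pr}, \cite[Lemma 1]{Xu}. This is a projective birational morphism which is an isomorphism away from the point, and whose fiber over it is a prime divisor $E_0$. The divisor $-E_0$ is $\mathbf{Q}$-Cartier and relatively ample, and $E_0$ together with the strict transform of $\Gamma$ gives a plt pair. For sufficiently divisible $n_0$, the sheaf $\OO(-n_0E_0)$ is generated by an ideal supported at the point.

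Apply this at the geometric generic point of $Z$, take a log resolution, and spread out. We obtain the following data.
\begin{itemize}
\item A smooth dense affine open set $Z^\circ\subset Z$, which lies in a chart $\{\sigma_0\neq0\}$ and misses the other components of $\Sigma$.
\item A finite \'etale cover $\tilde Z\rightarrow Z^\circ$. We write $y$ both for a point of $\tilde Z$ and for its image.
\item A smooth projective family $Y\rightarrow\tilde Z$, a relative simple normal crossing divisor $\sum E_i$, and a morphism $\pi:Y\rightarrow B$. Each $Y_y\rightarrow B$ is a log resolution of $(B,\Gamma)$ dominating a plt blow-up of $y$, and $\sum E_i$ contains the exceptional locus and the preimage of $\Gamma$. The divisor $E_0\cap Y_y$ is the strict transform of the exceptional divisor of that blow-up.
\item Finitely many sections $g_k$ of a fixed degree, depending regularly on $y$. Their only common zero is $y$. They generate $\OO(-n_0E_0)$ on the plt blow-up, and $\OO(-\sum n_iE_i)$ on $Y_y$.
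\end{itemize}
Let $a_i>0$ be the log discrepancy of $E_i$, and put $c=a_0/n_0$ and $\beta=\sum|g_k|^2$. The plt condition says that
\begin{equation} \label{plt}
a_i>cn_i\qquad(i\neq0).
\end{equation}

Fix the integers
$$q_0=\lceil(\kappa+2)/\gamma_0\rceil,\qquad k_0=2q_0C_0,\qquad j_0=(k_0+1)n_0.$$
Let $\aj{j}\subset\OO_{B,y}$ be the ideal of germs vanishing to order at least $j$ along $E_0$. It contains $\mathfrak{m}_y^j$. We regard sections as functions by dividing by a power of $\sigma_0$. For a polynomial $P(z)$, let $\|P\|$ be the norm of its coefficient vector.

After shrinking $Z^\circ$, we may assume that for $j\le j_0+1$ the polynomials of degree at most $j_0+1$ which lie in $\aj{j}$ form an algebraic vector bundle over $\tilde Z$. We may also assume that for $j<j_0$ there is an algebraic bundle $V_j$ of polynomials of degree at most $j$ which maps isomorphically onto $\aj{j}/\aj{j+1}$ at each $y$.

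Put $\Sigma'=\Sigma\setminus Z^\circ$ and $\La=\La_{\Sigma'}(y)$. We write $F\preceq G$ for $F\le\La^CG$, and $F\approx G$ if $F\preceq G\preceq F$. The sets $\{\dist(y,\Sigma')\ge r\}\subset\tilde Z$ are compact. Hence {\it every locally bounded semialgebraic function on $\tilde Z$ is $\preceq1$}. This principle gives four estimates.

\medskip
(a) We have $|\sigma_0(y)|\succeq1$. In a ball of radius $\La^{-C}$ about $y$, the set $\Sigma$ agrees with $Z^\circ$, and a point $z$ of it has distance $\preceq|z-y|^2$ from the tangent plane at $y$.

\medskip
(b) If $Q\in\aj{j_0}$ is a polynomial of degree at most $j_0+1$, then
$$|Q(p)|\preceq\|Q\|\,|p-y|^{k_0+1}\qquad(p\in B,\ |p-y|\le1).$$
Indeed, $Q$ is a section of $\OO(-(k_0+1)n_0E_0)$ on the normal plt blow-up. So $|Q|^2\preceq\|Q\|^2\beta^{k_0+1}$ on this set, and $\beta\preceq|z-y|^2$.

\medskip
(c) The manifold $Y_y$ is covered by $\preceq1$ unit coordinate polydiscs, whose doubles are also charts. In each of them, $E_i$ is either absent or a coordinate hyperplane $\{w_i=0\}$, and
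$$\beta\approx\prod|w_i|^{2n_i},\qquad\pi^*\mu\approx\prod|w_i|^{2a_i-2}\,d\lambda.$$
The products are over the divisors present, and $\lambda$ is Lebesgue measure.

To see this, cover $Y$ by finitely many affine open sets carrying relative \'etale coordinates which include equations for the $E_i$. Each point of $Y_y$ is the center of a polydisc in one of these coordinate systems on which the relevant units and Jacobians are bounded above and below. The best radius and bounds are semialgebraic, and are locally uniform in $y$ by properness. So they are controlled by powers of $\La$. Shrink, recenter and rescale these polydiscs, and take a subcover. We take them small enough that $|z|\preceq1$ on the double of any chart which meets $\pi^{-1}(B_{|\sigma_0(y)|/C}(y))$.

\medskip
(d) Let $P\in V_j$ be nonzero. In a chart where $E_0$ is present, let $\tilde P$ be the restriction of $w_0^{-j}P\circ\pi$ to $\{w_0=0\}$. Then
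$$\lambda\{|\tilde P|\le\tau\|P\|\}\preceq\tau^\gamma.$$
Indeed, $\tilde P$ represents a nonzero section of a line bundle on the connected manifold $E_0\cap Y_y$. These sections form an algebraic family, so their vanishing orders are bounded by a fixed $k$. By the principle above, at each point some derivative of $\tilde P$ of order at most $k$ is $\succeq\|P\|$, while those of order at most $k+1$ are $\preceq\|P\|$. Now apply van der Corput's sublevel set estimate \cite{CCW} on cubes of side $\La^{-C}$.

\subsection*{Peak sections and their jets}

Put
$$\ep=e^{-\La^3},\qquad\mathcal{S}=\{\ep/2\le\beta\le\ep\},\qquad\tilde\mu=\beta^{-c}\mu|_{\mathcal{S}}.$$
In a chart, $\tilde\mu\preceq\prod|w_i|^{2(a_i-cn_i)-2}d\lambda$. The factor $|w_0|^{-2}$ is only integrated over a region where $\log(1/|w_0|)\le C\La^3$. The other factors are integrable by (\ref{plt}). Together with the same computation for $\int\beta^{-c/2}d\mu$, this gives
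\begin{equation} \label{mass}
\tilde\mu(\mathcal{S})\preceq1,\qquad\mu\{\beta\le\ep\}\preceq\ep^{c/2}.
\end{equation}
By (c), the set $\{\beta\le\ep\}$ lies within distance $e^{-\gamma\La^3}$ of $y$. So $|\psi-\psi(y)|\le1$ on it, by (\ref{envelope}) and Lemma \ref{chain}.

Let $q$ be $1$ or $q_0$. Call a section $s$ {\it $q$-bounded} if its degree is $qT+O(1)$ and $|s|^2\preceq e^{q\psi}$. Call it a {\it $q$-peak} if in addition $|s(y)|^2\succeq e^{q\psi(y)}$. The constants in the lemmas below depend on the constants implied in these definitions. By Cauchy's estimates and Lemma \ref{chain}, a $q$-peak satisfies $|s|\ge|s(y)|/2$ on $\{\beta\le\ep\}$.

\begin{lemma} \label{peak}
There is a $q$-peak of degree $\lceil qT\rceil+b$, for every large fixed $b$. Moreover, let $s\in\aj{j}$ be $q$-bounded, with $1\le j<j_0$, and put
$$W=1+\frac{|s|^2e^{-q\psi}}{\beta^{j/n_0}},\qquad\alpha=\min(1,cn_0/j).$$
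Then $\int W^{-\alpha}d\tilde\mu\succeq1$.
\end{lemma}
\begin{proof}
Define
\begin{align*}
\Phi&=q\psi+c\log\beta+\alpha\log W\\
&=(1-\alpha)q\psi+(c-\alpha j/n_0)\log\beta+\alpha\log\left(|s|^2+e^{q\psi}\beta^{j/n_0}\right).
\end{align*}
The second expression shows that $\ddc\Phi\ge-(qT+C)\omega_B$ and $e^\Phi\preceq e^{q\psi}$. Add to $\Phi$ the uniformly bounded function $\La^{-3}\log(\beta+\ep)$. If $m=\lceil qT\rceil+b$ with $b$ large, then (H) applies to the sum, with
$$\Theta=\omega_B+\La^{-3}\,\frac{\ep\sqrt{-1}\,\partial\beta\wedge\dbar\beta}{\beta(\beta+\ep)^2}.$$

Let $\sigma$ be a linear form with $|\sigma|\le|\sigma(y)|=1$. Let $\theta$ be a cut-off function equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. The form $g=\sigma^m\dbar\theta(\beta/\ep)$ is supported in $\mathcal{S}$, and $|g|^2_\Theta\le C\La^3$. So we can solve $\dbar u=g$ with
$$\int|u|^2e^{-\Phi}d\mu\preceq e^{-q\psi(y)}\int W^{-\alpha}d\tilde\mu.$$
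Then $F=\theta(\beta/\ep)\sigma^m-u$ is a section of degree $m$.

Near a general point of $E_0$ the function $W$ is bounded, so $e^{-\Phi}\mu$ is comparable to $|w_0|^{-2}d\lambda$, which is not integrable. As $u$ is holomorphic near $y$, this forces $u(y)=0$. Thus $|F(y)|=1$. By (\ref{BM2}) and (\ref{mass}),
$$|F|^2\preceq e^{q\psi-q\psi(y)}\left(\ep^{c/2}+\int W^{-\alpha}d\tilde\mu\right).$$
Evaluating at $y$ gives the second assertion. For the first, run the same argument with $s=0$ and use (\ref{mass}): the section $e^{q\psi(y)/2}F$ is a $q$-peak.
\end{proof}

\begin{lemma} \label{jets}
Let $s_1$ be a $q$-peak and let $s$ be $q$-bounded. There is a polynomial $P$ of degree at most $j_0$ with $\|P\|\preceq1$ and $s-Ps_1\in\aj{j_0}$.
\end{lemma}
\begin{proof}
If $P$ has bounded degree and $\|P\|\preceq1$, then $s-Ps_1$ defines a $q$-bounded section, after multiplication by a bounded power of $\sigma_0$. By induction on $j$, it is therefore enough to prove the following. If $s\in\aj{j}$ is $q$-bounded, and $P\in V_j$ is defined by $s-Ps_1\in\aj{j+1}$, then $R=\|P\|\preceq1$. This is clear for $j=0$, so assume that $j\ge1$ and $R\ge1$.

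Let $\tau=\La^{-K}$, with $K$ to be chosen. The implied constants below do not depend on $K$, provided that $T$ is large in terms of $K$. In each chart, discard the points of $\mathcal{S}$ where $|w_i|\le\tau$ for some divisor $E_i$ with $i\neq0$. If $E_0$ is present, also discard the points whose projection to $\{w_0=0\}$ satisfies $|\tilde P|\le\tau R$. By (\ref{plt}), (d) and H\"older's inequality, the discarded set has $\tilde\mu$-measure $\preceq\tau^\gamma$.

Consider a remaining point. Since $\beta\le\ep$, (c) shows that $E_0$ is present in the chart and that $|w_0|\le e^{-\gamma\La^3}$. On the doubled chart, the function $s-Ps_1$ is divisible by $w_0^{j+1}$ and bounded by $Re^{CT\log\La}$. At our point, the function $s_1$ has modulus at least $e^{-CT\log\La}$. Since $T\log\La\le\La^2$, it follows that
$$|s/s_1|\ge\tfrac12\tau R|w_0|^j.$$
Also $\beta^{j/n_0}\preceq|w_0|^{2j}$, and $s_1$ is a peak. Hence $W\succeq\tau^2R^2$ at this point.

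Lemma \ref{peak} and (\ref{mass}) now give
$$1\preceq\tau^\gamma+(\tau R)^{-2\alpha}.$$
Fix $K$ so large that the first term can be absorbed. Then $R\preceq1$.
\end{proof}

\subsection*{Zeros of peak sections}

\begin{lemma} \label{zeros}
A $1$-peak $s$ of degree at least $T$ has no zeros in a ball of radius $\La^{-C}$ about $y$.
\end{lemma}
\begin{proof}
Let $\delta$ be the Euclidean distance from $y$ to the zero set of $s$ in $B\cap\mathbf{C}^M$. By (a), it is enough to show that $\delta\succeq1$, and we may suppose that $\delta$ is smaller than any fixed power of $1/\La$.

We first find a zero which is not too close to $\Sigma$. Write $z-y=(z',z'')$ in unitary coordinates, with $z'$ tangent to $Z$. Suppose that every zero in $\{|z'|<2\delta,\ |z''|<2\delta\}$ has $|z''|\le\delta/2$. These zeros form a nonempty analytic set of pure dimension $\kappa-1\ge\dim Z$. Its projection to the ball $\{|z'|<2\delta\}$ is proper, hence finite, hence surjective. So there is a zero with $z'=0$ and $|z''|\le\delta/2$, contrary to the definition of $\delta$. Using (a), we conclude that there is a point $p$ with
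$$s(p)=0,\qquad|p-y|\le3\delta,\qquad\dist(p,\Sigma)\succeq\delta.$$

Put $\La_p=\La_\Sigma(p)$, so that $\La_p\preceq1/\delta$. Since $\Sigma$ is good and $\psi\le\phi$, there is a section $s_p$ with $\La_p^{-C_0}e^\psi\le|s_p|^2\le e^\psi$ on the ball of radius $\La_p^{-C_0}$ about $p$. Equalize the degrees of $s$ and $s_p$ using a linear form of norm $1$ at $p$. On this ball $s/s_p$ is then a holomorphic function which vanishes at $p$, and $|s/s_p|^2\preceq\La_p^{C_0}$. Cauchy's estimates on $X$ and Lemma \ref{chain} give
\begin{equation} \label{vanish}
|s|^2e^{-\psi}\preceq\delta^{-4C_0}\,\dist(\cdot\,,p)^{2\gamma_0}
\end{equation}
wherever $C\,\dist(\cdot\,,p)^{\gamma_0}\le\La_p^{-C_0}$. On the rest of $B$, (\ref{vanish}) holds because $|s|^2\preceq e^\psi$.

Take $q=q_0$. Since $q\gamma_0\ge\kappa+2$ and $\mu$ is finite,
$$\int\frac{|s|^{2q}e^{-q\psi}}{|z-p|^{2\kappa+4}}\,d\mu\preceq\delta^{-2k_0}.$$
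Apply (S) to $\sigma_0s^q$ with $\Phi=q\psi$. We get an identity of functions
$$s^q=\sum_i(z_i-p_i)F_i.$$
We have $|z-p|^2\le(1+|z|^2)(1+|p|^2)$. So each $F_i$ defines a section of degree $q\deg s+\kappa+2$, with $\int|F_i|^2e^{-q\psi}d\mu\preceq\delta^{-2k_0}$. By (\ref{BM2}), $\delta^{k_0}F_i$ is $q$-bounded.

Now apply Lemma \ref{jets} with the $q$-peak $s^q$. There are polynomials $P_i$ of degree at most $j_0$ with $\|P_i\|\preceq\delta^{-k_0}$ and $F_i-P_is^q\in\aj{j_0}$. As $s(y)\neq0$, the polynomial
$$Q=1-\sum_i(z_i-p_i)P_i$$
lies in $\aj{j_0}$. By (b),
$$1=|Q(p)|\preceq\delta^{-k_0}\delta^{k_0+1}=\delta,$$
as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
We show that $\Sigma'$ is good. First let $y\in Z^\circ$. By Lemma \ref{peak} there is a $1$-peak $s_0$ of degree $m\ge m_0$, which we scale so that $|s_0|^2\le e^\psi$. Choose $C_1$ with $|s_0(y)|\ge2\La^{-C_1}e^{\psi(y)/2}$.

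Let $s$ be any section of degree $m$ with $|s|^2\le e^\psi$, and let $|\zeta|\le\La^{-C_1}$. The sections $s_0-\zeta s$ are $1$-peaks with uniform constants. By Lemma \ref{zeros}, none of them vanishes on a certain ball $B_r(y)$, with $r=\La^{-C}$. Hence $s_0\neq0$ and $h_m\le\La^{C_1}|s_0|$ on this ball. By Lemma \ref{divisor}(i), the function $u=\phi-\log|s_0|^2$ satisfies
$$u\le C\log\La-\log|J|^2,\qquad\ddc u=\ddc\phi+m\chi\ge-\omega_0$$
on $f^{-1}(B_r(y))$.

Apply the mean value inequality to $u$ on coordinate balls of radius $r/C$ in $X$. The average of $-\log|J|^2$ over such a ball is at most $C(1+\log(1/r))$, because $\log|J|^2$ is a fixed quasi-plurisubharmonic function. So $u\le C\log\La$ on $f^{-1}(B_{r/2}(y))$. This is (\ref{good}) at $y$, with a new constant.

Finally let $y\notin\Sigma'$ be arbitrary, put $\La=\La_{\Sigma'}(y)$, and take $K$ large. If $\dist(y,\Sigma)\ge\La^{-K}$, then $\La_\Sigma(y)\le\La^{K+1}$, and we use the fact that $\Sigma$ is good. Otherwise a nearest point $y'\in\Sigma$ lies in $Z^\circ$, and $\La_{\Sigma'}(y')\le2\La$. The ball just found at $y'$ then contains $B_{\La^{-K}}(y)$, and we use the same section.
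\end{proof}

\section{Curvature estimates along the flow}

We can now prove the main theorem. On a bounded time interval there is nothing to show, so let $t_0$ be large. By (\ref{basic}), the potential $\phi(t_0)$ satisfies the hypotheses of Theorem \ref{C0} with $T=t_0/\ell$ and with $a$ independent of $t_0$. Let $\psi$ be the function given by that theorem. The bound on $\dot\phi$ in (\ref{basic}) gives
$$|\phi-\psi|\le C\log t_0\qquad\textrm{on}\ X\times[t_0,t_0+1].$$
By Theorem \ref{C2}, $\tr_\omega\omega_0\le t_0^C$ at time $t_0+1$. Since
$$\tr_{\omega_0}\omega\le C\,(\tr_\omega\omega_0)^{n-1}\,\frac{\omega^n}{\omega_0^n}$$
and $\omega^n\le t^C\omega_0^n$, we obtain
$$t^{-N}\omega_0\le\omega(t)\le t^N\omega_0$$
for all large $t$.

For the curvature, we use the interior estimates of Sherman and Weinkove \cite[Theorem 1.1]{SW}. They state that if a solution of the K\"ahler-Ricci flow satisfies $L^{-1}\omega_0\le\omega\le L\omega_0$ on a fixed coordinate ball for a time interval of length one, then
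$$|\nabla^k\Rm|^2_\omega\le C_kL^{4(k+2)}$$
on the ball of half the radius at the final time. The constant depends only on $k$, $\omega_0$ and the ball. Apply this on $[t-1,t]$, with $L=t^N$, to a fixed finite cover of $X$. The main theorem follows.

\end{document}
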